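\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\oL}{\overline{\Lambda}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title{Onsager's Vortex Ensemble at a Fixed Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study point vortices with circulations of either sign in a simply connected planar domain, distributed according to the microcanonical measure on a single energy surface. We construct this invariant measure at every energy and find its mean field limit at every positive energy, without smoothing the interaction, thickening the surface or assuming equivalence of ensembles. We also prove that the inverse temperature, defined as the logarithmic derivative of the density of states, converges at all but countably many positive energies, and that it is negative above an explicit energy, as Onsager predicted.
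\end{abstract}

\maketitle

\section{Introduction}

Consider $N$ point vortices in a bounded, simply connected domain $\Lambda\subset\R^2$ with smooth boundary and area $1$. Their positions solve
\begin{equation}\label{ode}
\begin{cases}
\gamma_i\dot x_i=N\nabla^\perp_{x_i}H_N(x),\qquad 1\le i\le N,\\
x(0)\in\cX_N,
\end{cases}
\end{equation}
where $\cX_N$ is the set of $N$-tuples of distinct points of $\Lambda$. The conserved energy is
\begin{equation}\label{H}
H_N(x)=\frac1{N^2}\Big(\sum_{i<j}\gamma_i\gamma_jG(x_i,x_j)+\frac12\sum_i\gamma_i^2R(x_i)\Big).
\end{equation}
Here $G(x,y)=-\frac1{2\pi}\log|x-y|+g(x,y)$ is the Dirichlet Green function of $-\Delta$, and $R(x)=g(x,x)$. There are $q$ species of vortices. Species $a$ consists of $N_a$ vortices with circulation $\Gamma_a\ne0$, and $N_a/N\to n_a>0$. No assumption is made on the signs of the $\Gamma_a$ or on the total circulation.

Onsager \cite{On} proposed that the equilibrium of \eqref{ode} is described by the measure $\delta(H_N-E)\,dx$. The phase space has finite volume, so he argued that the total mass of this measure must decrease at high energy. The temperature is then negative, and vortices of like sign should gather into large coherent structures. Joyce and Montgomery \cite{JM} formally derived an elliptic equation for these structures. The choice of scaling matters, since Fr\"ohlich and Ruelle \cite{FR} found no negative temperatures in the ordinary thermodynamic limit of the neutral gas. The normalization in \eqref{H} is the mean field one.

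\subsection{The microcanonical measure}
We begin with the objects in Onsager's argument. Let $\PP$ be Lebesgue measure on $\Lambda^N$.

\begin{definition}\label{def:micro}
The density of states $\Omega_N$ is the continuous density of $H_N$ under $\PP$. The surface measure, the microcanonical measure and the inverse temperature at energy $E$ are
\[
\sigma_E=\lim_{\delta\to0}\frac{1_{\{|H_N-E|<\delta\}}}{2\delta}\,\PP,\qquad
\nu_{N,E}=\frac{\sigma_E}{\Omega_N(E)},\qquad
\beta_N(E)=\frac1N\frac{\Omega_N'(E)}{\Omega_N(E)},
\]
where the limit is a weak limit taken at fixed $N$.
\end{definition}

By the coarea formula, $\sigma_E$ is surface area divided by $|\nabla H_N|$ wherever the gradient is nonzero. Since $H_N$ has singularities and may have critical points, it is not obvious that the definition makes sense at every $E$. We will prove that it does.

\begin{definition}
A state is a $q$-tuple $\rho=(\rho_a)$ of probability measures on $\oL$. Its vorticity is $\omega=\sum_an_a\Gamma_a\rho_a$. If each $\rho_a$ has a density, denoted by the same letter, we set $I(\rho)=\sum_an_a\int\rho_a\log\rho_a$, and otherwise $I(\rho)=\infty$. When $I(\rho)<\infty$, the stream function and the energy are
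\[
\psi(x)=\int G(x,y)\omega(y)\,dy,\qquad \cE(\rho)=\frac12\int\psi\,\omega .
\]
For $E>0$ let $S(E)=\sup\{-I(\rho):\cE(\rho)=E\}$, and let $\cM_E$ be the set of maximizers. The energy of the uniform state is $E_0=\frac12(\sum_an_a\Gamma_a)^2\iint G$.
\end{definition}

A configuration determines the state $L_N$ whose $a$-th component is the empirical measure of species $a$. The problem is to show that $L_N$ concentrates on $\cM_E$ under $\nu_{N,E}$, and to determine the limit of $\beta_N(E)$.

The canonical ensemble is well understood. Its mean field limit for one species is due to Caglioti, Lions, Marchioro and Pulvirenti \cite{CLMP1} and to Kiessling \cite{Ki}, and Bodineau and Guionnet \cite{BG} proved a large deviation principle for more general circulations. However, it was shown in \cite{CLMP2} that in some domains the function $S$ is not concave and the canonical ensemble misses the states of high energy. The microcanonical ensemble must therefore be studied directly.

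Eyink and Spohn \cite{ES} did this for a regularized interaction and an energy shell of positive width. For one species with the true interaction, \cite{CLMP2} analyzes the variational problem and proves a microcanonical limit when the ensembles are equivalent. The closest result to ours is that of Kiessling and Lebowitz \cite{KL}. They removed the equivalence assumption by replacing $\delta(H_N-E)$ with a Gaussian whose variance tends to zero \emph{after} $N\to\infty$. We take these limits in the order required by Definition \ref{def:micro}. To our knowledge this has remained open without an equivalence assumption, even for one species, and we know of no earlier proof that $\beta_N$ converges.

\begin{theorem}\label{thm:inv}
There is an $N_0$ such that for $N\ge N_0$ the density $\Omega_N$ exists and belongs to $C^2(\R)$. For every $E\in\R$ the measure $\sigma_E$ exists, has total mass $\Omega_N(E)$, and is carried by $\{x\in\cX_N:H_N(x)=E\}$. The solution of \eqref{ode} is global for $\sigma_E$-almost every initial configuration, and the flow preserves $\sigma_E$.
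\end{theorem}

Our main result identifies the limit of these measures.

\begin{theorem}\label{thm:main}
Let $E>0$ and $E_N\to E$.
\begin{enumerate}
\item The set $\cM_E$ is nonempty and compact. For each $\rho\in\cM_E$ there is a unique $\beta=\beta(\rho)\in\R$ such that
\begin{equation}\label{mfe}
\rho_a=\frac{e^{-\beta\Gamma_a\psi}}{\int e^{-\beta\Gamma_a\psi}},\qquad
-\Delta\psi=\sum_an_a\Gamma_a\rho_a,\qquad \psi|_{\partial\Lambda}=0 .
\end{equation}
\item We have $N^{-1}\log\Omega_N(E_N)\to S(E)$. For each $\epsilon>0$ there is $c>0$ such that, for large $N$,
\[
\nu_{N,E_N}\big(\dist(L_N,\cM_E)\ge\epsilon\big)\le e^{-cN}.
\]
\item The left and right derivatives of $S$ at $E$ exist and equal $\beta_-=\min_{\cM_E}\beta$ and $\beta_+=\max_{\cM_E}\beta$ respectively. They agree for all but countably many $E$, and
\begin{equation}\label{temp}
\beta_-\le\liminf_{N\to\infty}\beta_N(E_N)\le\limsup_{N\to\infty}\beta_N(E_N)\le\beta_+ .
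\end{equation}
\item If $E>E_0$ then $\beta_+<0$. If $E<E_0$ then $\beta_->0$.
\end{enumerate}
\end{theorem}

Thus at \emph{every} energy above $E_0$, the temperature of the finite system is negative for large $N$. For equal numbers of vortices with circulations $\pm1$ we have $E_0=0$, and \eqref{mfe} is the equation of Joyce and Montgomery. We do not address the ergodicity of $\nu_{N,E}$.

Section 2 outlines the method, which comes from Brereton's work on the derivative nonlinear Schr\"odinger equation \cite{Br}. Section 3 contains the estimates on energy shells, and Section 4 bounds the conditional density of the energy. We construct and analyze $\sigma_E$ in Section 5, prove Theorem \ref{thm:main} in Section 6, and complete the proof of Theorem \ref{thm:inv} in Section 7.

\subsection{Notation}
The space of states is compact in the weak topology, which we metrize by the bounded Lipschitz distance. The closed $\delta$-neighborhood of a set $\cC$ is $\cC^\delta$. Constants $c,C>0$ never depend on $N$.

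Let $\Theta$ be a conformal map from the unit disc $\D$ onto $\Lambda$. It extends to a smooth diffeomorphism of the closures \cite[Chapter 3]{Po}, and
\begin{equation}\label{conf}
\begin{split}
G(\Theta(z),\Theta(w))&=G_\D(z,w)=-\frac1{2\pi}\log\Big|\frac{w-z}{1-\bar zw}\Big|,\\
R(\Theta(z))&=\frac1{2\pi}\log\big((1-|z|^2)|\Theta'(z)|\big).
\end{split}
\end{equation}
In particular $g$ is smooth on $\oL^2$ except at the points $(x,x)$ with $x\in\partial\Lambda$, and $\int e^{|R|}<\infty$. With $d$ the diameter of $\Lambda$, the maximum principle gives $0\le G(x,y)\le\frac1{2\pi}\log(d/|x-y|)$.

\section{An overview of the fixed energy argument}

Oh and Quastel \cite{OQ} constructed Gibbs measures on level sets of conserved quantities as limits of measures on thin shells. Brereton \cite{Br} found a way to estimate such a measure on each individual level set. He differentiates a volume integral with respect to a scaling, which plays the part of the divergence theorem. Since no single scaling is sufficient, he splits the surface measure into pieces and attaches a different scaling to each piece. We apply this idea to the energy surface of \eqref{ode}.

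A simple example shows what scaling can do. Let $x$ be uniform in $\D$ and let $H(x)=-\log|x|$. The map $x\mapsto e^{-t}x$ raises $H$ by $t$ and multiplies area by $e^{-2t}$. Hence the density of $H$ is $\Omega(E)=2e^{-2E}$ for $E>0$. In terms of the generator $X=-x\cdot\nabla$, this says
\begin{equation}\label{toy}
\frac{\Omega'}{\Omega}=\frac{\dv X}{XH}=-2 .
\end{equation}
Formulas of this kind for the microcanonical temperature are familiar in physics \cite{Ru}.

For $N$ vortices we will use scalings that act only in a small part of $\Lambda$. Near each $\rho\in\cM_E$, one of them changes $H_N$ at a rate bounded away from zero. It carries volume from an energy shell across the exact surface, which bounds $\Omega_N(E)$ from below. It also gives an analogue of \eqref{toy}, whose right side is close to $N\beta(\rho)$.

The difficulty is the rest of the surface, where $H_N$ may have critical points. Estimates on shells cannot control this part. For instance, the function $x_1x_2$ on a square centered at the origin has a density that is infinite at $0$. In \cite{Br} the density of the mass is bounded using the characteristic function of only a few Fourier modes. Our substitute is Corollary \ref{cor:dens}: if all but a bounded number of vortices are frozen, then $H_N$ has a conditional density that is bounded by a power of $N$, \emph{wherever} the frozen vortices are. It follows that an event which ignores these few vortices has surface measure at most a power of $N$ times its volume.

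\section{Probabilistic bounds on $H_N$}

In this section we prove the large deviation bounds for energy shells. The approach is a standard one, and the only issue is the singularity of $G$.

\subsection{Bounds on the singular part}
For $0<r\le d$ let $\ell_r(x)=1_{\{|x|\le r\}}\log(d/|x|)$. Let $G_r$ be $G$ multiplied by a continuous function of $|x-y|$ with values in $[0,1]$, equal to $0$ on $[0,r/2]$ and to $1$ on $[r,\infty)$. Then $G_r$ is continuous on $\oL^2$, and $0\le G-G_r\le\ell_r(x-y)$. The functional $\cE_r(\rho)=\frac12\iint G_r\,d\omega\,d\omega$ is continuous on the space of states.

\begin{lemma}\label{lem:approx}
For every $\delta>0$,
\[
\lim_{r\to0}\limsup_{N\to\infty}\frac1N\log\PP\big(|H_N-\cE_r(L_N)|>\delta\big)=-\infty .
\]
\end{lemma}

\begin{proof}
Set $Y=N^{-2}\sum_{i<j}\ell_r(x_i-x_j)$. For fixed $r$,
\[
|H_N-\cE_r(L_N)|\le CY+CN^{-2}\sum_i|R(x_i)|+o(1),
\]
where the last term is deterministic and comes from $N_a/N-n_a$. Markov's inequality gives $\PP(\sum_i|R(x_i)|>\delta N^2)\le C^Ne^{-\delta N^2}$, so it remains to estimate $Y$.

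Fix $\epsilon\in(0,1)$. Let $A_n$ be the event that no closed disc of radius $r$ contains more than $\epsilon N$ of the points $x_1,\dots,x_n$. On $A_{n-1}$, at most $\epsilon N$ of the numbers $\ell_r(x_n-x_j)$ with $j<n$ are nonzero. By convexity,
\[
\exp\Big(\frac1{\epsilon N}\sum_{j<n}\ell_r(x_n-x_j)\Big)\le1+\frac1{\epsilon N}\sum_{j<n}\big(e^{\ell_r(x_n-x_j)}-1\big).
\]
The integral of the right side in $x_n$ is at most $1+Cr/\epsilon$. Integrating out $x_N,x_{N-1},\dots$ in turn, we obtain $\EE[1_{A_N}e^{NY/\epsilon}]\le e^{CNr/\epsilon}$. Therefore
\[
\PP(\{Y>\delta\}\cap A_N)\le e^{-N(\delta-Cr)/\epsilon}.
\]
There is a family of $Cr^{-2}$ discs of radius $2r$ such that every disc of radius $r$ meeting $\Lambda$ lies in one of them. Hence $\PP(A_N^c)\le Cr^{-2}2^N(Cr^2)^{\epsilon N}$ for small $r$. Let $N\to\infty$, then $r\to0$, and finally $\epsilon\to0$.
\end{proof}

We need a similar approximation for states.

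\begin{lemma}\label{lem:cont}
If $I(\rho)<\infty$, then $\psi$ is continuous on $\oL$ and vanishes on $\partial\Lambda$. For each $A<\infty$, we have $\cE_r\to\cE$ uniformly on the compact set $\{I\le A\}$. In particular $\cE$ is continuous on this set.
\end{lemma}

\begin{proof}
The inequality $st\le e^s+t\log_+t$ gives
\begin{equation}\label{young}
\int\ell_r(x-y)\rho_a(y)\,dy\le Cr+\int_{|y-x|\le r}\rho_a\log_+\rho_a .
\end{equation}
This tends to zero uniformly in $x$. So $\psi$ is the uniform limit of the continuous functions $\int G_r(\cdot,y)\omega(y)\,dy$, which vanish on $\partial\Lambda$.

On $\{I\le A\}$, the right side of \eqref{young} is at most $C(A)$, and $\int_{\{\rho_b>K\}}\rho_b\le C(A)/\log K$ for $K>1$. Splitting $\rho_b$ at height $K$, we find
\[
\iint\ell_r(x-y)\rho_b(x)\rho_a(y)\,dx\,dy\le K\int_{\R^2}\ell_r+\frac{C(A)}{\log K}.
\]
Let $r\to0$ and then $K\to\infty$.
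\end{proof}

\subsection{Bounds on energy shells}
We apply Sanov's theorem \cite[Theorem 6.2.10]{DZ} to each of the independent species. It shows that $L_N$ satisfies the large deviation principle under $\PP$, with speed $N$ and rate function $I$. For a closed set $\cC$ of states we write
\[
S(E,\cC)=\sup\{-I(\rho):\rho\in\cC,\ I(\rho)<\infty,\ \cE(\rho)=E\}.
\]

\begin{proposition}\label{prop:shell}
For every closed set $\cC$,
\begin{equation}\label{shellup}
\lim_{\delta\to0}\limsup_{N\to\infty}\frac1N\log\PP\big(L_N\in\cC^\delta,\ |H_N-E|\le\delta\big)\le S(E,\cC).
\end{equation}
If $I(\rho)<\infty$, $U$ is a neighborhood of $\rho$, and $\delta>0$, then
\begin{equation}\label{shelllow}
\liminf_{N\to\infty}\frac1N\log\PP\big(L_N\in U,\ |H_N-\cE(\rho)|<\delta\big)\ge-I(\rho).
\end{equation}
\end{proposition}

\begin{proof}
Fix a real number $A<-S(E,\cC)$. By Lemma \ref{lem:cont} and compactness, for small $\delta$ no state in $\cC^\delta\cap\{I\le A\}$ satisfies $|\cE-E|\le3\delta$. Choose $r$ so that $|\cE-\cE_r|\le\delta$ on $\{I\le A\}$, and so that the probability in Lemma \ref{lem:approx} is at most $e^{-AN}$ for large $N$. The closed set $\cC^\delta\cap\{|\cE_r-E|\le2\delta\}$ does not meet $\{I\le A\}$. Sanov's upper bound now shows that the left side of \eqref{shellup} is at most $-A$.

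For \eqref{shelllow}, apply Sanov's lower bound to $U\cap\{|\cE_r-\cE(\rho)|<\delta/2\}$, which is a neighborhood of $\rho$ for small $r$. Then subtract the probability of $\{|H_N-\cE_r(L_N)|>\delta/2\}$, which is negligible for small $r$ by Lemma \ref{lem:approx}.
\end{proof}

\section{Boundedness of the conditional density}

We now show that the interaction between two bounded groups of vortices is enough to smooth the distribution of the energy. Let $\lambda$ be normalized area on $\D$ or on a product of copies of $\D$. All polynomials in this section are real polynomials in two real variables, and $\|P\|=\sup_\D|P|$. The derivative in the first variable is $\partial_1$.

\begin{lemma}\label{lem:osc}
Let $\phi$ be real valued and smooth on $\D$ outside a finite set. Suppose that outside this set $\partial_1\phi=P/Q$ and $0<Q\le1$, where $P,Q$ are polynomials of degree at most $m$, with $m\ge1$. Then
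\[
\Big|\int e^{i\phi}\,d\lambda\Big|\le C(m)\|P\|^{-1/(m+1)} .
\]
\end{lemma}

\begin{proof}
The Remez inequality of Brudnyi and Ganzburg \cite{BrG} gives
$\lambda(|P|<\epsilon)\le C(m)(\epsilon/\|P\|)^{1/m}$, and this set contains $\{|\partial_1\phi|<\epsilon\}$. Consider a horizontal chord that avoids the finite set. On it $\partial_1\phi$ is a rational function of bounded degree. So, up to finitely many points, $\{|\partial_1\phi|\ge\epsilon\}$ consists of at most $C(m)$ intervals on which $\partial_1\phi$ is monotone. By van der Corput's lemma \cite[Chapter VIII]{St}, the integral of $e^{i\phi}$ over each interval is at most $C/\epsilon$ in modulus. Integrate over the chords and take $\epsilon=\|P\|^{1/(m+1)}$.
\end{proof}

The exponent in this lemma is small. We improve it by using many vortices, through a Cauchy--Schwarz argument like the symmetrization of G\"otze \cite{Go}.

\begin{proposition}\label{prop:osc}
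There are integers $k,l$ and a constant $C$ such that, for all $\tau\in\R$ and all measurable functions $a$ on $\D^k$ and $b$ on $\D^l$ with $|a|,|b|\le1$,
\begin{equation}\label{osc}
\Big|\iint a(z)b(w)\exp\Big(i\tau\sum_{i=1}^k\sum_{j=1}^lG_\D(z_i,w_j)\Big)\,d\lambda(z)\,d\lambda(w)\Big|\le C(1+|\tau|)^{-4}.
\end{equation}
\end{proposition}

\begin{proof}
Set $n=16$, choose $k$ with $2k>n(8n+1)$, and set $l=8(16k+2)$. We may assume $|\tau|\ge1$. Apply the Cauchy--Schwarz inequality in $w$ and expand the square. The integral in $w$ then factors, so the square of the left side of \eqref{osc} is at most
\begin{equation}\label{CS}
\iint\Big|\int_\D e^{i\tau\Psi(w)}d\lambda(w)\Big|^l\,d\lambda(z)\,d\lambda(z'),\qquad
\Psi(w)=\sum_{i=1}^k\big(G_\D(z_i,w)-G_\D(z_i',w)\big).
\end{equation}
For $z,w\in\D$, the derivative of $G_\D(z,w)$ with respect to $\operatorname{Re}w$ is
\begin{equation}\label{kappa}
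\kappa(z,w)=-\frac1{2\pi}\operatorname{Re}\frac{1-|z|^2}{(w-z)(1-\bar zw)} .
\end{equation}
Let $Q_0(z,w)=\frac1{16}|w-z|^2|1-\bar zw|^2\le1$. Both $Q_0$ and $\kappa Q_0$ are polynomials of degree at most $4$ in each of $z$ and $w$. Hence $\partial_1\Psi=P/Q$, where $Q(w)=\prod_iQ_0(z_i,w)Q_0(z_i',w)$ and both $P$ and $Q$ have degree at most $8k$. By Lemma \ref{lem:osc}, the integrand in \eqref{CS} is at most $C|\tau|^{-8}$ whenever $\|P\|>|\tau|^{-1/2}$. It therefore suffices to prove that
\begin{equation}\label{small}
\lambda\big(\{(z,z'):\|P\|\le\epsilon\}\big)\le C\epsilon^{n}\qquad\text{for all }\epsilon>0 .
\end{equation}

Fix $n+2k$ points in $\{|\zeta|\le1/2\}$ with mutual distances greater than $2\eta$, for some $\eta>0$. Each $z_i$ or $z_i'$ lies within $\eta$ of at most one of them. So there is a set $Z$ of $n$ of these points on which $Q\ge c$. If $\|P\|\le\epsilon$, then $|\partial_1\Psi(\zeta)|\le C\epsilon$ for all $\zeta\in Z$. There are finitely many possibilities for $Z$. Thus \eqref{small} follows if we show, for each fixed $Z$, that the random vector
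\[
(\partial_1\Psi(\zeta))_{\zeta\in Z}=\sum_{i=1}^k\big(\xi(z_i)-\xi(z_i')\big),\qquad \xi(z)=(\kappa(z,\zeta))_{\zeta\in Z},
\]
has a bounded density on $\R^n$.

For $t\in\R^n$ put $\phi_t(z)=t\cdot\xi(z)$. Then $\partial_1\phi_t=P_t/\prod_{\zeta\in Z}Q_0(\cdot,\zeta)^2$, where $P_t$ has degree at most $8n$ and is linear in $t$. If $t_\zeta\ne0$, then near $\zeta$ the function $\partial_1\phi_t$ equals $-\frac{t_\zeta}{2\pi}\operatorname{Re}(\zeta-z)^{-2}$ plus a smooth function. Hence $t\mapsto P_t$ is injective, and $\|P_t\|\ge c|t|$. By Lemma \ref{lem:osc}, the characteristic function of $\xi$ is $O(|t|^{-1/(8n+1)})$. Its $2k$-th power is integrable on $\R^n$ by the choice of $k$. This gives the bounded density and proves \eqref{small}.
\end{proof}

A \emph{block} is a set $B$ of $k+l$ indices belonging to species $1$. From now on $N$ is large enough that $N_1>4(k+l)$, and we fix four disjoint blocks $B_1,\dots,B_4$.

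\begin{corollary}\label{cor:dens}
Let $B$ be a block, and fix any distinct positions $x_{B^c}$ in $\Lambda$ for the other vortices. The conditional law of $H_N$ has a $C^2$ density $f_B(E)=f_B(E;x_{B^c})$, and
\[
f_B+|f_B'|+|f_B''|\le K_N:=CN^6 ,
\]
where $C$ does not depend on $x_{B^c}$. In addition, if $F(x)=\prod_iF_i(x_i)$ with each $F_i$ bounded and measurable, then the image of $F\,\PP$ under $H_N$ has a continuous density.
\end{corollary}

\begin{proof}
Divide $B$ into groups of sizes $k$ and $l$, and use the coordinates \eqref{conf}. The interaction between the groups is $\Gamma_1^2N^{-2}\sum_{i,j}G_\D(z_i,w_j)$. Every other term of $H_N$ depends on at most one of the groups. In $\EE[Fe^{itH_N}\mid x_{B^c}]$, these other terms, the factors $F_i$ and the Jacobians $|\Theta'|^2$ can all be absorbed into $a$ and $b$. Proposition \ref{prop:osc} gives
\[
\big|\EE[Fe^{itH_N}\mid x_{B^c}]\big|\le C\prod_i\|F_i\|_\infty\,(1+|t|/N^2)^{-4}.
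\]
Both statements follow by Fourier inversion.
\end{proof}

\section{Analysis of the measure $\sigma_E$}

In this section we construct $\sigma_E$, bound it from above, and derive the form of the divergence theorem that we need.

\subsection{The limit measure}

\begin{proposition}\label{prop:sigma}
We have $\Omega_N\in C^2(\R)$. For every $E$, the measure $\sigma_E$ exists, has mass $\Omega_N(E)$, and is carried by $\{x\in\cX_N:H_N=E\}$. If $F$ is bounded and continuous on $\cX_N$, then $E\mapsto\int F\,d\sigma_E$ is continuous and is the density of the image of $F\,\PP$ under $H_N$. If $B$ is a block and $F\ge0$ is a Borel function of $x_{B^c}$, then
\begin{equation}\label{marg}
\int F\,d\sigma_E=\EE[F\,f_B(E)]\le K_N\,\EE[F].
\end{equation}
\end{proposition}

\begin{proof}
By Corollary \ref{cor:dens}, $\Omega_N=\EE[f_B]$ is bounded and $C^2$. For $F\in C(\oL^N)$ let $\Omega_F$ be the density of the image of $F\,\PP$. Then $|\Omega_F|\le\|F\|_\infty\Omega_N$. By the same corollary $\Omega_F$ is continuous when $F$ is a polynomial, and by uniform approximation it is continuous for all $F$. For each $E$, the positive functional $F\mapsto\Omega_F(E)$ defines a measure $\sigma_E$ on $\oL^N$. This measure is weakly continuous in $E$, and it is the limit in Definition \ref{def:micro}. We also have $\EE[F\theta(H_N)]=\int\theta(E)\int F\,d\sigma_E\,dE$ for all bounded Borel $F$ and $\theta$, by a monotone class argument.

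If $F$ is a continuous function of $x_{B^c}$, the first two expressions in \eqref{marg} are continuous versions of the same density. So they agree for every $E$, and the identity extends to Borel functions. Each of the events $\{x_i=x_j\}$ and $\{x_i\in\partial\Lambda\}$ ignores one of the four blocks. By \eqref{marg}, $\sigma_E$ is therefore carried by $\cX_N$. Weak continuity now extends to bounded functions that are continuous only on $\cX_N$. Finally, if $F$ has compact support in $\cX_N\setminus\{H_N=E\}$, then $\Omega_F$ vanishes near $E$.
\end{proof}

\subsection{Upper bounds on the energy surface}
Let $L'$ be the empirical state of the vortices outside $B_1$, and let $H'$ be the sum of the terms of $H_N$ that involve no vortex of $B_1$. We write $f=f_{B_1}$. Clearly $\dist(L_N,L')\le C/N$. The energies are also close.

\begin{lemma}\label{lem:remove}
For all $\delta>0$ and $E\in\R$,
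\[
\PP(|H_N-H'|>\delta)+\sigma_E(|H_N-H'|>\delta)\le C^Ne^{-c\delta N^2}.
\]
\end{lemma}

\begin{proof}
For $b=2,3$, let $Y_b$ be the sum of the absolute values of the terms of $H_N-H'$ that involve no vortex of $B_b$. Each term involves at most one vortex outside $B_1$, so $|H_N-H'|\le Y_2+Y_3$. Moreover,
\[
Y_b\le\frac C{N^2}\sum_{i\in B_1}\Big(|R(x_i)|+\sum_{j\ne i}G(x_i,x_j)\Big).
\]
Given $x_i$, the variables $G(x_i,x_j)$ are independent, and $\sup_x\int e^{G(x,y)}dy<\infty$. So the exponential of each parenthesis has expectation at most $C^N$. Markov's inequality gives $\PP(Y_b>\delta/2)\le C^Ne^{-c\delta N^2}$. Since $Y_b$ ignores $B_b$, \eqref{marg} gives the same bound for $\sigma_E$.
\end{proof}

The next result transfers the upper bound from shells to the surface. It also controls a derivative, which we will need for the temperature.

\begin{proposition}\label{prop:upper}
Let $\cC$ be closed and $E_N\to E$. Then each of the quantities
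\[
\sigma_{E_N}(L_N\in\cC),\qquad \sigma_{E_N}(L'\in\cC),\qquad \EE\big[1_{\{L'\in\cC\}}|f'(E_N)|\big]
\]
satisfies $\limsup_{N\to\infty}N^{-1}\log(\,\cdot\,)\le S(E,\cC)$.
\end{proposition}

\begin{proof}
Let $A_\delta=\{L'\in\cC^\delta,\ |H'-E_N|\le\delta\}$, an event that ignores $B_1$. For large $N$, Lemma \ref{lem:remove} gives
\begin{equation}\label{Adelta}
\PP(A_\delta)\le\PP\big(L_N\in\cC^{3\delta},\ |H_N-E|\le3\delta\big)+C^Ne^{-c\delta N^2}.
\end{equation}
We have $H_N=E_N$ almost everywhere for $\sigma_{E_N}$. So by \eqref{marg} and Lemma \ref{lem:remove}, the first two quantities are at most $K_N\PP(A_\delta)+C^Ne^{-c\delta N^2}$.

For the third, note that $f\ge0$ and $|f''|\le K_N$ on $\R$. Taylor's formula then gives $|f'|^2\le2K_Nf$. We use $|f'|\le K_N$ on $A_\delta$. On $\{|H'-E_N|>\delta\}$ we use the last inequality, the Cauchy--Schwarz inequality and \eqref{marg}. This yields
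\[
\EE\big[1_{\{L'\in\cC\}}|f'(E_N)|\big]\le K_N\PP(A_\delta)+\big(2K_N\,\sigma_{E_N}(|H'-H_N|>\delta)\big)^{1/2}.
\]
The result follows from Lemma \ref{lem:remove}, \eqref{Adelta} and \eqref{shellup}, on letting $N\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Analysis of the local scalings}

\begin{definition}
A local scaling is a vector field $v(x)=\varphi(x)(x-x_0)$, where $\varphi\in C_c^\infty(\Lambda)$ and $x_0\in\R^2$. Let $T_t$ be its flow, acting on $\Lambda$ or on all the vortices at once. We set
\[
X=\sum_iv(x_i)\cdot\nabla_{x_i},\qquad D_N=XH_N,\qquad J_N=\frac1N\sum_i\dv v(x_i).
\]
Let $k_v(x,y)=(v(x)\cdot\nabla_x+v(y)\cdot\nabla_y)G(x,y)$ for $x\ne y$, and let $k_v(x,x)=0$. For a state $\rho$, put
\[
\cD_v(\rho)=\frac12\iint k_v\,d\omega\,d\omega,\qquad \cJ_v(\rho)=\sum_an_a\int\dv v\,d\rho_a .
\]
\end{definition}

The flow $T_t$ preserves $\cX_N$, and $\dv X=NJ_N$. Because all the vortices move along the same field, the singularity of $\nabla G$ cancels in $k_v$. This cancellation is familiar from the weak formulation of the Euler equations \cite{Sc}.

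\begin{lemma}\label{lem:scal}
For each local scaling there is a constant $C_0$ such that $|D_N|,|XD_N|,|J_N|\le C_0$ for all $N$. Let $I(\rho)<\infty$. Then $\cD_v$ is continuous at $\rho$. For each $\epsilon>0$ there is a neighborhood $U$ of $\rho$ such that, for large $N$,
\[
|D_N-\cD_v(\rho)|+|J_N-\cJ_v(\rho)|<\epsilon\qquad\text{whenever }L_N\in U\text{ or }L'\in U .
\]
\end{lemma}

\begin{proof}
Applying $v(x)\cdot\nabla_x+v(y)\cdot\nabla_y$ to $\log|x-y|$ gives
\[
\frac{(v(x)-v(y))\cdot(x-y)}{|x-y|^2},
\]
which is bounded. A second application also gives a bounded function, because $v$ and $(v\cdot\nabla)v$ are Lipschitz. The corresponding derivatives of $g$ and $R$ are bounded because $v$ has compact support in $\Lambda$. This proves the first statement.

It also shows that $D_N=\cD_v(L_N)+o(1)$ and $J_N=\cJ_v(L_N)+o(1)$ uniformly on $\cX_N$. The bounded kernel $k_v$ is continuous off the diagonal, and the diagonal is null for each $\rho_a\otimes\rho_b$. Hence $\cD_v$ is continuous at $\rho$. The last statement follows, since $\cJ_v$ is continuous and $\dist(L_N,L')\le C/N$.
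\end{proof}

We finish this section with the analogue of \eqref{toy}.

\begin{lemma}\label{lem:div}
Let $F$ be smooth on $\cX_N$, with $F$ and $XF$ bounded. Then for every $E$,
\begin{equation}\label{div}
\frac d{dE}\int FD_N\,d\sigma_E=\int\big(NJ_NF+XF\big)\,d\sigma_E .
\end{equation}
\end{lemma}

\begin{proof}
Let $\theta\in C_c^\infty(\R)$ and $u=\theta(H_N)F$. The integral $\int(u\circ T_t)\det DT_t\,dx$ does not depend on $t$. Since $u$ and $Xu$ are bounded, we may differentiate it at $t=0$. We get
\[
\EE\big[\theta'(H_N)FD_N\big]+\EE\big[\theta(H_N)(XF+NJ_NF)\big]=0 .
\]
This is \eqref{div} in the sense of distributions. Both integrals in \eqref{div} are continuous in $E$ by Proposition \ref{prop:sigma}, so the identity holds pointwise.
\end{proof}

\section{The mean field limit}

We now have the tools to prove Theorem \ref{thm:main}. Throughout this section $E>0$ and $E_N\to E$.

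\subsection{The entropy maximizers}
For one species, the existence of maximizers and the mean field equation are proved in \cite{CLMP2}. We give an argument that allows both signs.

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
We first check that some state with $I<\infty$ has energy $E$. Take every $\rho_a$ to be the image under $\Theta$ of the uniform measure on $\{1-\eta<|z|<1\}$. Then $|\psi|\le C|\log(1-\eta)|$, so the energy tends to $0$ as $\eta\to0$. If instead $\rho_1$ is uniform on a disc that shrinks to an interior point, and the other components equal $1$, then the energy tends to $\infty$. A convex combination of two such states has energy $E$. By Lemma \ref{lem:cont} and the lower semicontinuity of $I$, the set $\cM_E$ is nonempty and compact. The same reasoning shows that
\begin{equation}\label{gap}
S(E,\cC)<S(E)\qquad\text{for every closed }\cC\text{ disjoint from }\cM_E .
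\end{equation}

Let $\rho\in\cM_E$, with stream function $\psi$. Since $\omega\in L\log L$, the Calder\'on--Zygmund theorem \cite{CZ} gives $\psi\in W^{2,1}_{\rm loc}$. The gradient of a $W^{1,1}_{\rm loc}$ function vanishes almost everywhere on each level set \cite[Lemma 7.7]{GT}. Applying this to $\psi$ and then to its first derivatives, we see that $\omega=0$ almost everywhere on each level set of $\psi$. Now $\omega\ne0$ because $E>0$, so the $\rho_a$ cannot all be carried by level sets of $\psi$. Hence
\[
2E=\sum_an_a\int\Gamma_a\psi\,\rho_a<\sum_an_a\max_{\oL}(\Gamma_a\psi).
\]

For $b\in\R$ let $\rho^b_a=e^{-b\Gamma_a\psi}/\int e^{-b\Gamma_a\psi}$. Let $\omega^b$ be its vorticity, and put $h(b)=\int\psi\,\omega^b$. The function $h$ is continuous and strictly decreasing, as $\psi$ is not constant. Its limit at $-\infty$ is $\sum_an_a\max(\Gamma_a\psi)>2E$. Its limit at $+\infty$ is $\sum_an_a\min(\Gamma_a\psi)\le0$, since $\psi$ vanishes on the boundary. So $h(\beta)=2E$ for exactly one $\beta$. For this value,
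\[
I(\rho)-I(\rho^\beta)=\sum_an_a\int\rho_a\log\frac{\rho_a}{\rho_a^\beta}.
\]

Suppose that $\rho\ne\rho^\beta$. Then there is $\eta>0$ such that $I(\rho^b)<I(\rho)$ for $|b-\beta|\le\eta$. For these $b$,
\[
\cE\big((1-t)\rho+t\rho^b\big)=E+t\big(h(b)-2E\big)+O(t^2).
\]
If $t>0$ is small, this is greater than $E$ at $b=\beta-\eta$ and less than $E$ at $b=\beta+\eta$. It therefore equals $E$ for some $b$ in between. By convexity the corresponding state has $I<I(\rho)$, a contradiction. Thus $\rho=\rho^\beta$, which is \eqref{mfe}.
\end{proof}

By \eqref{mfe} and elliptic regularity, each maximizer is bounded, and smooth in $\Lambda$. We next attach a scaling to it.

\begin{lemma}\label{lem:trans}
Let $\rho\in\cM_E$. Then $\cJ_v(\rho)=\beta(\rho)\cD_v(\rho)$ for every local scaling $v$, and there is a local scaling with $\cD_v(\rho)=1$. The function $\beta$ is continuous on $\cM_E$, and
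\begin{equation}\label{tangent}
S(E+s)\ge S(E)+\beta(\rho)s+o(s)\qquad\text{as }s\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\omega$ is bounded, $\cD_v(\rho)=\int\omega\,v\cdot\nabla\psi$. Integrating by parts and using $\nabla\rho_a=-\beta\Gamma_a\rho_a\nabla\psi$ gives $\cJ_v(\rho)=\beta\cD_v(\rho)$.

On the nonempty open set where $-\Delta\psi=\omega\ne0$, the function $\psi$ is not locally constant. So $\omega\nabla\psi\ne0$ at some point $y\in\Lambda$. Choose $x_0$ with $\omega(y)(y-x_0)\cdot\nabla\psi(y)>0$, and let $\varphi\ge0$ be a suitably normalized bump function near $y$. Then $\cD_v(\rho)=1$. Near $\rho$ in $\cM_E$ we have $\beta=\cJ_v/\cD_v$, so $\beta$ is continuous at $\rho$ by Lemma \ref{lem:scal}.

Finally, let $\rho_t$ be the image of $\rho$ under $T_t$. Its energy is $C^1$ in $t$, with derivative $\cD_v(\rho)=1$ at $t=0$. Also $-I(\rho_t)=-I(\rho)+\sum_an_a\int\rho_a\log\det DT_t$ has derivative $\cJ_v(\rho)=\beta(\rho)$ there. Using $\rho_t$ as a competitor gives \eqref{tangent}.
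\end{proof}

\subsection{Computing the entropy}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Proposition \ref{prop:upper}, with $\cC$ the whole space, gives the upper bound $\limsup N^{-1}\log\Omega_N(E_N)\le S(E)$.

For the lower bound, take $\rho\in\cM_E$ and a local scaling with $\cD_v(\rho)=1$. By Lemma \ref{lem:scal} there is a neighborhood $U$ of $\rho$ such that $D_N\ge1/2$ when $L_N\in U$ and $N$ is large. Let $0<\delta<1/(32C_0)$ and
\[
A=\{L_N\in U,\ |H_N-E|<\delta/2\}.
\]
For $x\in A$ and $|t|\le8\delta$, the bound on $XD_N$ gives $1/4\le D_N(T_tx)\le C_0$. For large $N$ we also have $|H_N(x)-E_N|<\delta$. So as $t$ runs over $[-8\delta,8\delta]$, the value $H_N(T_tx)$ crosses the whole interval $(E_N-\delta,E_N+\delta)$. For $\eta<\delta$, the orbit thus spends time at least $2\eta/C_0$ in $\Sigma_\eta=\{|H_N-E_N|<\eta\}$. The Jacobian of $T_t$ is at most $e^{C_0N|t|}$. By Fubini's theorem,
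\[
\frac{2\eta}{C_0}\PP(A)\le\int_{-8\delta}^{8\delta}\PP(T_{-t}\Sigma_\eta)\,dt\le16\delta\,e^{8C_0\delta N}\,\PP(\Sigma_\eta).
\]
Divide by $2\eta$ and let $\eta\to0$ at fixed $N$. We obtain
\[
\Omega_N(E_N)\ge\frac{e^{-8C_0\delta N}}{16C_0\delta}\,\PP(A).
\]
By \eqref{shelllow}, $\liminf N^{-1}\log\Omega_N(E_N)\ge S(E)-8C_0\delta$, and $\delta$ is arbitrarily small.

The concentration estimate now follows from Proposition \ref{prop:upper} and \eqref{gap}, applied to $\cC=\{\dist(\cdot,\cM_E)\ge\epsilon\}$.
\end{proof}

\subsection{Computing the temperature}
We decompose $\sigma_E$ into finitely many pieces, each with its own scaling, and a remainder.

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
By Lemma \ref{lem:trans}, the extrema $\beta_\pm$ exist. Fix $\epsilon>0$. For each $\rho\in\cM_E$ choose a local scaling with $\cD_v(\rho)=1$. By Lemmas \ref{lem:scal} and \ref{lem:trans}, $\rho$ has a neighborhood $U$ such that, for large $N$,
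\begin{equation}\label{ratio}
D_N\ge\tfrac12\quad\text{and}\quad\beta_--\epsilon\le J_N/D_N\le\beta_++\epsilon\qquad\text{whenever }L'\in U .
\end{equation}
Choose a function $\zeta$ on states, with values in $[0,1]$, that is supported in $U$ and equals $1$ near $\rho$. We can take $\zeta$ to be a smooth function of the integrals of finitely many smooth test functions. By compactness there are finitely many such functions $\zeta_1,\dots,\zeta_m$ for which $\prod_j(1-\zeta_j)$ vanishes near $\cM_E$. Define
\[
\chi_j=\zeta_j(L')\prod_{i<j}\big(1-\zeta_i(L')\big)\quad(1\le j\le m),\qquad \chi_0=\prod_{j=1}^m\big(1-\zeta_j(L')\big).
\]
These functions sum to $1$. Hence $\Omega_N=\sum_{j=0}^m\Omega^{(j)}$, where $\Omega^{(j)}(E)=\int\chi_j\,d\sigma_E=\EE[\chi_jf(E)]$.

Let $j\ge1$, and let $X,D_N,J_N$ refer to the scaling attached to $\zeta_j$. The function $F=\chi_j/D_N$, extended by zero, is smooth on $\cX_N$. Both $F$ and $XF$ are bounded uniformly in $N$, by \eqref{ratio} and Lemma \ref{lem:scal}. So Lemma \ref{lem:div} gives
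\begin{equation}\label{piece}
\frac1N(\Omega^{(j)})'(E_N)=\int\chi_j\frac{J_N}{D_N}\,d\sigma_{E_N}+O\Big(\frac{\Omega_N(E_N)}N\Big).
\end{equation}
The remainder $\chi_0$ vanishes unless $L'$ lies in a fixed closed set disjoint from $\cM_E$. By Proposition \ref{prop:upper}, \eqref{gap} and part (2),
\[
\Omega^{(0)}(E_N)+|(\Omega^{(0)})'(E_N)|\le e^{-cN}\Omega_N(E_N)
\]
for large $N$. Sum \eqref{piece} over $j$, divide by $\Omega_N(E_N)$, and use \eqref{ratio}. Since $\epsilon$ is arbitrary, this proves \eqref{temp}.

We have proved part (2) and \eqref{temp} for every sequence $E_N\to E$. So for each $\epsilon>0$ there is a fixed interval around $E$ on which $\Omega_N>0$ and $\beta_--\epsilon\le\beta_N\le\beta_++\epsilon$ for all large $N$. Integrating and using part (2), we find
\[
\beta_--\epsilon\le\frac{S(E+s)-S(E)}s\le\beta_++\epsilon
\]
for small $s\ne0$. Together with \eqref{tangent}, this shows that the right derivative is $\beta_+$ and the left derivative is $\beta_-$.

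If $\beta_-<\beta_+$, choose a rational $b$ strictly between them. Then $E$ is a strict local minimum of $e\mapsto S(e)-be$. A function on an interval has at most countably many strict local minima, so there are at most countably many such $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(4)]
Let $\rho\in\cM_E$ with $E\ne E_0$, and let $\omega_0=\sum_an_a\Gamma_a$ be the vorticity of the uniform state. Since $\rho$ is not uniform, \eqref{mfe} gives
\begin{equation}\label{sign}
0<\sum_an_a\int(\rho_a-1)\log\rho_a=-\beta\int\psi\,(\omega-\omega_0).
\end{equation}
The kernel $G$ is positive definite, so $\int\psi(\omega-\omega_0)\ge E-E_0$. Hence $\beta<0$ if $E>E_0$.

Suppose that $E<E_0$ and $\beta<0$. By \eqref{sign}, the energy initially decreases along the segment from $\rho$ to the uniform state. It ends at $E_0>E$, so it equals $E$ at an interior point. There $I<I(\rho)$ by convexity, a contradiction. As \eqref{sign} also excludes $\beta=0$, we have $\beta>0$.
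\end{proof}

\section{Proof of invariance}

In this last section $N$ is fixed. Collisions are known to be improbable for Lebesgue measure, by the work of D\"urr and Pulvirenti \cite{DP} and Donati \cite{Do}. That gives global solutions on almost every energy surface. We use a Lyapunov function, as they do, and \eqref{marg} lets us treat every surface. Define
\[
W(x)=\sum_{i<j}G(x_i,x_j)-\sum_iR(x_i).
\]
By \eqref{conf}, $W\to\infty$ as $x$ leaves every compact subset of $\cX_N$. Let $\dot W$ be its derivative along \eqref{ode}.

\begin{lemma}\label{lem:W}
For every $E$ we have $\dot W\in L^1(\sigma_E)$.
\end{lemma}

\begin{proof}
Because $\nabla u\cdot\nabla^\perp u=0$ for any function $u$, the function $\dot W$ is a linear combination of the terms
\[
\nabla_{x_i}G(x_i,x_j)\cdot\nabla_{x_i}^\perp G(x_i,x_{j'})\quad(j\ne j'),\qquad
\nabla_{x_i}G(x_i,x_j)\cdot\nabla^\perp R(x_i).
\]
Each involves at most three vortices, and so ignores one of the four blocks. By \eqref{marg} it is enough to prove Lebesgue integrability, which we check in the coordinates \eqref{conf}.

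From $1-|w|^2\le2|1-\bar zw|$ we get $|\nabla_zG_\D(z,w)|\le C/|z-w|$. This handles the terms of the first kind, and also the contribution of $\log|\Theta'|$ to those of the second kind. What remains is a multiple of $(1-|z|^2)^{-1}\partial_\theta G_\D$, where $\theta=\arg z$. A direct computation gives
\[
\frac{|\partial_\theta G_\D(z,w)|}{1-|z|^2}
=\frac{(1-|w|^2)\,|\operatorname{Im}(z\bar w)|}{2\pi|z-w|^2|1-\bar zw|^2}
\le\frac{C}{|z-w|\,|1-\bar zw|}
\le\frac{C}{|z-w|^{3/2}(1-|z|)^{1/2}} .
\]
We used $|\operatorname{Im}(z\bar w)|\le|z-w|$ and $|1-\bar zw|\ge\max\{|z-w|,1-|z|\}$. The last expression is integrable on $\D^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inv}]
In view of Proposition \ref{prop:sigma}, only the statements about the flow remain. Let $O_t\subset\cX_N$ be the open set of configurations whose solution exists up to time $t$, and let $\Phi_t$ be the solution map on $O_t$. It is a diffeomorphism onto its image and preserves both $\PP$ and $H_N$. So for $F\in C_c(\Phi_t(O_t))$, the measures $F\,\PP$ and $(F\circ\Phi_t)\PP$ have the same image under $H_N$. Their continuous densities agree at every $E$. Therefore
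\begin{equation}\label{local}
(\Phi_t)_*\big(\sigma_E|_{O_t}\big)=\sigma_E|_{\Phi_t(O_t)} .
\end{equation}
By \eqref{local} and Lemma \ref{lem:W}, for each $T>0$,
\[
\int\int_0^T1_{O_t}(x)\,|\dot W(\Phi_tx)|\,dt\,d\sigma_E(x)\le T\int|\dot W|\,d\sigma_E<\infty .
\]
Hence, for $\sigma_E$-almost every $x$, the function $W$ stays bounded along the part of the orbit with $0\le t\le T$. That part remains in a compact subset of $\cX_N$, so the solution exists beyond time $T$. The same argument applies to negative times. Thus $O_t$ and $\Phi_t(O_t)=O_{-t}$ have full measure for every $t$, and \eqref{local} says that $\sigma_E$ is invariant.
\end{proof}

\end{document}
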